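\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
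\numberwithin{equation}{section}

\begin{document}

\title{When does a random hypersurface over a function field have a point?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $100\%$ of Fano hypersurfaces of dimension at least two over a global function field satisfy the Hasse principle. This is the function field form of a conjecture of Poonen and Voloch. It includes cubic surfaces, and there is no restriction on the constant field. We then replace the base curve by a smooth projective variety of any dimension $m$ over a finite field. For all but finitely many pairs $(d,n)$ with $d\geq2$ and $n\geq d^m$, we show that sections of a random family of degree $d$ hypersurfaces in $\P^n$ obey a local--global principle, and that the probability of having a section is an Euler product. In particular, most forms in more than $d^m$ variables have a zero over the function field, whereas the Tsen--Lang theorem asks for more than $d^{m+1}$ variables.
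\end{abstract}

\maketitle

\section{Introduction}

Let $Y\subset\P^\nu$ be a geometrically integral projective variety of dimension $m\geq1$ over $\F_q$, with function field $K$. For a line bundle $L$ on $Y$, let $V(L)$ be the finite vector space of forms
\[
 f=\sum_{i_0+\dots+i_n=d}a_{i_0\dots i_n}X_0^{i_0}\cdots X_n^{i_n},\qquad a_{i_0\dots i_n}\in H^0(Y,L),
\]
where $d\geq2$. Each $f$ cuts out a subscheme $X_f\subset Y\times\P^n$. We call $f$ \emph{soluble} if $X_f\to Y$ has a section; such an $f$ has a nontrivial zero over $K$. We call $f$ \emph{everywhere locally soluble} if there is a section over the completed local ring $\widehat\cO_P$ for each closed point $P\in Y$. If $Y$ is a smooth curve, these conditions say that the hypersurface has a point over $K$, respectively over every completion of $K$. The \emph{Hasse principle} is the assertion that the second condition implies the first.

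Over $\Q$, Poonen and Voloch \cite{PV} conjectured that the Hasse principle holds for $100\%$ of hypersurfaces in the Fano range $d\leq n$. Browning, Le Boudec, and Sawin \cite{BLS} proved this except for cubic surfaces. Over global function fields, the Hasse principle is known for individual hypersurfaces in narrower ranges. There is always a point when $n\geq d^2$ \cite{Lang}. Smooth cubics were treated by Browning and Vishe \cite{BV} for $n\geq7$ over $\F_q(t)$ in characteristic greater than $3$, and by Tian \cite{Tian} for $n\geq5$ in characteristic greater than $5$. We know of no earlier result in positive characteristic that reaches the whole Fano range.

Let $\rho_P$ be the Haar probability that a form of degree $d$ in $n+1$ variables over $\widehat\cO_P$ has a \emph{primitive} zero, that is, one with a unit coordinate. Put
\[
 \rho(L)=\frac{\#\{f\in V(L)\text{ soluble}\}}{\#V(L)},\qquad
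 \rho^{\mathrm{loc}}(L)=\frac{\#\{f\in V(L)\text{ everywhere locally soluble}\}}{\#V(L)}.
\]
Our first result is the Poonen--Voloch conjecture for Fano hypersurfaces over every global function field. It omits only conics, which always satisfy the Hasse principle.

\begin{theorem}\label{thm:curves}
Let $Y$ be a smooth curve, and let $2\leq d\leq n$ with $n\geq3$. Then
\[
 \lim_{\deg L\to\infty}\rho(L)=\lim_{\deg L\to\infty}\rho^{\mathrm{loc}}(L)=\prod_P\rho_P>0 .
\]
\end{theorem}

Over a base of dimension $m$, the inequality $n\geq d^m$ takes the place of the Fano condition.

\begin{theorem}\label{thm:main}
Let $Y$ be smooth. There is an integer $n_0$, depending only on $Y\subset\P^\nu$, such that whenever $d\geq2$ and $n\geq\max(d^m,n_0)$ we have
\[
 \lim_{h\to\infty}\rho(\cO(h))=\lim_{h\to\infty}\rho^{\mathrm{loc}}(\cO(h))=\prod_P\rho_P>0 .
\]
\end{theorem}

Smoothness enters only in identifying the local factors. Without it we get the following, which applies to every infinite finitely generated field of positive characteristic.

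\begin{theorem}\label{thm:singular}
For any $Y$ there are $n_0$ and $C$ such that whenever $d\geq2$ and $n\geq\max(d^m,n_0)$ we have
$\liminf_{h\to\infty}\rho(\cO(h))\geq1-Cq^{-n}$.
\end{theorem}

\begin{remark}[the exponent]
The Tsen--Lang theorem \cite{Lang} gives every form a zero over $K$ when $n\geq d^{m+1}$, and over $\overline\F_q(Y)$ when $n\geq d^m$. Both bounds are optimal. Our theorems say that a typical form needs only as many variables as the second bound requires. If $n<d^m$, then a section of large degree has to satisfy more equations than it has coefficients, so $d^m$ is the natural limit for a counting argument. When $m=2$, the same inequality governs rational simple connectedness in the work of de Jong and Starr \cite{dJS}.
\end{remark}

\begin{remark}[scope]
For $m\geq2$, Theorem \ref{thm:main} is a local--global principle for sections, which play the role of integral points. For $K$-points it gives a lower bound. It also leaves out finitely many pairs $(d,n)$ for each $Y$, and we prove nothing about the range $n<d^m$.
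\end{remark}

As in \cite{BLS}, we compare the number of solutions of a suitable height with a localised count, in mean square over $f$. We express the difference as a sum over linear functionals $\beta$ on a space of sections of a line bundle on $Y$. The main point is that a pair of candidate solutions $x,y$ contributes only through those $\beta$ which annihilate all multiples of the minors $x_ay_b-x_by_a$. On a curve, the proof can then be finished with Riemann--Roch. In higher dimension we need to count multivariate Hankel matrices of given rank, and to show that a fixed power of a random ideal contains all forms of degree slightly larger than that of its generators.

Section \ref{sec:local} treats the local densities, and Section \ref{sec:variance} reduces the theorems to three estimates. We verify these for curves in Section \ref{sec:curves}. Sections \ref{sec:rank} and \ref{sec:generation} supply the two additional tools, and Section \ref{sec:final} proves Theorems \ref{thm:main} and \ref{thm:singular}.

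\section{Everywhere local solubility}\label{sec:local}

Write $\fm_P$ for the maximal ideal of $\widehat\cO_P$ and $q_P$ for the size of the residue field. There are $O_Y(q^{km})$ closed points of degree $k$. We assume throughout that $n\geq m+2$, so that
\begin{equation}\label{eq:zeta}
 \sum_Pq_P^{1-n}=O_Y(q^{-n}).
\end{equation}

\begin{definition}
For $r\geq1$, let $W_r\subset Y$ be the union of the schemes $\Spec(\widehat\cO_P/\fm_P^r)$ with $\deg P\leq r$. For a form $f$ over $\widehat\cO_P$, set
\[
 \sigma_{P,r}(f)=\#(\widehat\cO_P/\fm_P^r)\cdot\vol\{\xi\in\widehat\cO_P^{\,n+1}\text{ primitive}:f(\xi)\in\fm_P^r\}.
\]
Let $\sigma_r=\prod_{\deg P\leq r}\sigma_{P,r}$, and let $\rho_P^+$ be the probability that $\inf_r\sigma_{P,r}(f)>0$.
\end{definition}

Every finite subscheme of $Y$ lies in some $W_r$. We evaluate $\sigma_r$ on $f\in V(L)$ using any trivialisation of $L$ on $W_r$. For fixed $r$ and large $L$ (meaning that $\deg L$ or $h$ is large), the restriction $f|_{W_r}$ is uniformly distributed. So $\sigma_r(f)$ has the same law as it has for independent Haar random forms at the points $P$.

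If $f$ is everywhere locally soluble, then every $\sigma_{P,r}(f)$ is positive. By compactness, $\Prob(\sigma_{P,r}>0)$ decreases to $\rho_P$ as $r\to\infty$. Hence $\rho_P^+\leq\rho_P$ and
\begin{equation}\label{eq:upper}
 \limsup\rho(L)\leq\limsup\rho^{\mathrm{loc}}(L)\leq\prod_P\rho_P .
\end{equation}

\begin{lemma}\label{lem:tail}
We have $\rho_P^+>0$ and $1-\rho_P^+\leq68q_P^{1-n}$. Moreover, for each $\epsilon>0$ there is $\delta>0$ such that $\Prob(\sigma_r\geq\delta)\geq\prod_P\rho_P^+-\epsilon$ for all large $r$.
\end{lemma}

\begin{proof}
Let $q_P^n\tau_P$ be the number of nonzero solutions of $f=0$ over the residue field, and let $q_P^n\tau_P'$ be the number of these at which $\nabla f=0$. Hensel's lemma gives $\sigma_{P,r}\geq\tau_P-\tau'_P$ for all $r$. In particular $\rho_P^+>0$.

Vanishing at two distinct projective points are independent events, and being singular at a given point imposes $n+1$ linear conditions. Therefore
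\[
 \E\tau_P=1-q_P^{-n-1},\qquad \operatorname{Var}\tau_P\leq q_P^{1-n},\qquad \E\tau_P'\leq q_P^{-n}.
\]
Let $P$ range over a finite set of closed points, and put $\eta=\sum q_P^{1-n}$. If $\eta\leq1$, then independence gives $\E(\prod\tau_P-1)^2\leq4\eta$ and $\E(\prod\tau_P-\prod(\tau_P-\tau_P'))\leq\eta$. By Markov's inequality,
\[
 \Prob\Big(\prod(\tau_P-\tau_P')<\tfrac12\Big)\leq68\eta,
\]
and this is trivial if $\eta>1$. Taking a single point gives the bound for $1-\rho_P^+$.

By \eqref{eq:zeta} we may now choose $r_0$ so that, for every $r$, the factors of $\sigma_r$ with $\deg P>r_0$ have product at least $\frac12$ with probability at least $1-\epsilon/2$. It remains to choose $\delta$ so that $\prod_{\deg P\leq r_0}\inf_r\sigma_{P,r}\geq2\delta$ with probability at least $\prod_{\deg P\leq r_0}\rho_P^+-\epsilon/2$.
\end{proof}

\begin{lemma}\label{lem:smooth}
If $Y$ is smooth at $P$, then $\rho_P^+=\rho_P$.
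\end{lemma}

\begin{proof}
Write $O=\widehat\cO_P=\F_{q_P}[[t_1,\dots,t_m]]$ and $\fm=\fm_P$, and let $p$ be the characteristic. We first show that for almost every $f$, and every primitive zero $x$ of $f$, the entries of $\nabla f(x)$ generate an ideal containing a power of $\fm$.

Let $N=(m+1)\binom{n+d}{d}$. Let $\Delta\subset\A^N$ be the closed set of tuples $(F_0,\dots,F_m)$ of degree $d$ forms having a common projective zero at which $\nabla F_0=0$. Its codimension is at least $(n+1+m)-n=m+1$. Suppose that $\nabla f(x)$ vanishes modulo a prime $\fp$. Differentiating $f(x)=0$ with respect to each $t_i$ shows that $(f,\partial_{t_1}f,\dots,\partial_{t_m}f)$ lies in $\Delta$ modulo $\fp$. We must rule this out for all $\fp$ in $U=\Spec O\setminus\{\fm\}$.

Following Poonen \cite{Poonen}, we generate a Haar random $f$ as
\[
 f=f_0+g_0^{(p)}+t_1g_1^{(p)}+\dots+t_mg_m^{(p)},
\]
where $f_0,g_0,\dots,g_m$ are independent and Haar random, and $(p)$ raises each coefficient to the $p$-th power. Then $\partial_{t_i}f=\partial_{t_i}f_0+g_i^{(p)}$. Fix $f_0$ and view the $N$ coefficients of the $g_i$ as indeterminates. Over each point of $U$, the map $(g_i)\mapsto(f,\partial_{t_1}f,\dots,\partial_{t_m}f)$ is finite. So the preimage of $\Delta$ in $\A^N_U$ has dimension at most $(m-1)+(N-m-1)<N$.

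Now substitute random elements of $O$ for the indeterminates one at a time. Consider an irreducible component whose generic point lies over $\fp\in U$. The next hyperplane contains it for at most one class of the substituted value modulo $\fp$, and such a class has measure zero. Thus the dimension drops at each step almost surely, and the final intersection is empty, as required.

Next suppose that $f(x)=0$ with $x$ primitive, and that the entries of $\nabla f(x)$ generate an ideal containing $\fm^c$. For $u$ in $\Lambda=(\fm^{c+1})^{\oplus(n+1)}$ write $f(x+u)=\lambda(u)+Q(u)$, where $\lambda$ is linear and $Q$ collects the terms of higher degree. By choosing preimages of monomials, we obtain a continuous additive map $s\colon\fm^{2c+2}\to\Lambda$ with $\lambda s=\mathrm{id}$ that lowers $\fm$-adic order by at most $c$. Since $Q(u)-Q(u')$ has order at least $c+1$ more than $u-u'$, the map $\varphi(u)=u+s(Q(u))$ is an isometry of $\Lambda$. It therefore preserves measure. As $f(x+u)=\lambda(\varphi(u))$, and $\Lambda\cap\lambda^{-1}(\fm^r)$ has index at most $\#(O/\fm^r)$ in $\Lambda$, we get $\sigma_{P,r}(f)\geq\vol\Lambda$ for every $r$.
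\end{proof}

In view of \eqref{eq:zeta}, \eqref{eq:upper} and the two lemmas, all three theorems follow once we prove, under their respective hypotheses, that
\begin{equation}\label{eq:goal}
 \liminf\rho(L)\geq\prod_P\rho_P^+ .
\end{equation}

\section{A variance estimate}\label{sec:variance}

Let $L$ run through a sequence of line bundles as in the theorems. For each $L$ we will choose a second line bundle $M$, also growing, and look for zeros of $f$ in $\cX=H^0(M)^{n+1}$. We write tensor products of line bundles multiplicatively, and put
\[
 T=H^0(LM^d),\qquad \mu=\#\cX/\#T .
\]
For fixed $r$ and large $L$, the sections of $L$, $M$ and $LM^d$ will restrict surjectively to $W_r$.

\begin{definition}
A linear functional on the sections of a line bundle is \emph{$r$-major} if it kills every section that vanishes on $W_r$. Otherwise it is \emph{$r$-minor}.
\end{definition}

Suppose that $\cG\subset\cX$ consists of tuples $x$ which have no common zero on $Y$ and for which the map $V(L)\to T$, $f\mapsto f(x)$, is surjective. For $x\in\cG$, let $\mathcal C_r(x)$ be the set of pairs $(y,\beta)$, with $y\in\cG\setminus\F_qx$ and $\beta\in T^*$ $r$-minor, such that
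\begin{equation}\label{eq:linked}
 \beta(f(y))=0\quad\text{for all $f\in V(L)$ with $f(x)=0$.}
\end{equation}
For such $y$ the minors $x_ay_b-x_by_a$ are not all zero, because $H^0(\cO_Y)=\F_q$. Define
\[
 b_r=\frac{\#\{x\in\cX\setminus\cG\text{ with no common zero on }W_r\}}{\#\cX},\qquad
 c_r=\max_{x\in\cG}\frac{\#\mathcal C_r(x)}{\#\cX}.
\]

\begin{proposition}\label{prop:variance}
The inequality \eqref{eq:goal} holds provided that
\[
 \mathrm{(A)}\ \ \mu\to\infty,\qquad
 \mathrm{(B)}\ \lim_{r\to\infty}\limsup_Lb_r=0,\qquad
 \mathrm{(C)}\ \lim_{r\to\infty}\limsup_Lc_r=0 .
\]
\end{proposition}

\begin{proof}
Fix $r$ and a nontrivial additive character $\psi$ of $\F_q$. The number of zeros of $f$ in $\cG$ is
\[
 S(f)=\frac1{\#T}\sum_{x\in\cG}\sum_{\beta\in T^*}\psi(\beta(f(x))),
\]
and each such zero gives a section. Write $S=S_1+S_2$, separating the $r$-major $\beta$ from the $r$-minor ones. Then
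\[
 S_1(f)=\frac{\#H^0(\cO_{W_r})}{\#T}\,\#\{x\in\cG:f(x)|_{W_r}=0\}.
\]
If we enlarge $\cG$ to the set of all $x$ with no common zero on $W_r$, this expression becomes $\mu\sigma_r(f)$. For each such $x$, the restriction $f(x)|_{W_r}$ is uniformly distributed. So $\mu\sigma_r-S_1$ is nonnegative and has mean $b_r\mu$.

By orthogonality, $(\#T)^2\,\E|S_2|^2$ counts the tuples $(x,y,\alpha,\beta)$ with $x,y\in\cG$ and $\alpha,\beta$ $r$-minor such that $\alpha(f(x))=\beta(f(y))$ for all $f$. Here \eqref{eq:linked} holds, and by surjectivity $\alpha$ is determined by $(x,y,\beta)$. Treating the terms with $y\in\F_qx$ separately, we obtain $\E|S_2|^2\leq q\mu+c_r\mu^2$. Hence
\[
 \Prob(S=0\text{ and }\sigma_r\geq\delta)\leq\frac{2b_r}{\delta}+\frac{4}{\delta^2}\Big(\frac q\mu+c_r\Big).
\]
Choose $\delta$ by Lemma \ref{lem:tail}, let $L$ grow, and then let $r\to\infty$.
\end{proof}

\section{Hypersurfaces over curves}\label{sec:curves}

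Let $Y$ be a smooth curve of genus $g$, with $2\leq d\leq n$ and $n\geq3$. Let $h=\deg L$ be large, and put
\[
 e=\lfloor11h/10\rfloor,\qquad j=\lfloor2h/5\rfloor .
\]
A curve over a finite field has a divisor of degree one, so we may choose line bundles $M$, $A$, $B$ of degrees $e$, $j$, $j+g+1$. Let $\cG$ be the set of $x\in\cX$ with $\sum_ax_aH^0(A)=H^0(AM)$. Such $x$ have no common zero. Implied constants in this section depend on $Y$ and $n$. We use repeatedly that there are $O(q^k)$ effective divisors of degree $k$, and that those of degree at most $r$ lie in $W_r$.

\begin{lemma}\label{lem:curvegood}
Let $x\in\cG$ and $E=\ker(x\colon\cO^{n+1}\to M)$. Then $E\otimes B$ is globally generated. If $\deg A'\geq j+g$ and $i\geq0$, then the values at $x$ of the degree $i$ forms with coefficients in $H^0(A')$ fill $H^0(A'M^i)$.
\end{lemma}

\begin{proof}
We may work over $\overline\F_q$. Since $H^1(A)=0$, the definition of $\cG$ gives $H^1(E\otimes A)=0$. If $\deg A'\geq j+g$, then $A'A^{-1}$ has a nonzero section, so $H^1(E\otimes A')=0$. Taking $A'=B(-P)$ for each point $P$ proves the first claim. The vanishing also gives $\sum_ax_aH^0(A')=H^0(A'M)$, and the second claim follows by induction on $i$.
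\end{proof}

In particular, $f\mapsto f(x)$ is surjective for $x\in\cG$.

\begin{lemma}\label{lem:curvelinked}
Let $x\in\cG$ and $y\in\cG\setminus\F_qx$, and let $Z$ be the divisor of common zeros of the minors $x_ay_b-x_by_a$. Then $\deg Z\leq e+j+g+1$, and every $\beta$ satisfying \eqref{eq:linked} kills $H^0(LM^d(-Z))$.
\end{lemma}

\begin{proof}
Regard sections of $E$ as linear forms vanishing at $x$. Locally $E$ is generated by the forms $x_aX_b-x_bX_a$, so evaluation at $y$ maps $E$ onto $M(-Z)$. Hence the space $U=\{\ell(y):\ell\in H^0(E\otimes B)\}$ generates the line bundle $F=BM(-Z)$. This gives the bound on $\deg Z$.

Apply \eqref{eq:linked} to $f=\ell G$, where $G$ has degree $d-1$ and coefficients in $H^0(LB^{-1})$. By Lemma \ref{lem:curvegood} for $y$, the values $G(y)$ fill $H^0(F')$, where $F'=LB^{-1}M^{d-1}$. So $\beta$ kills $U\cdot H^0(F')$. We now use the base-point-free pencil trick. Over $\overline\F_q$, two elements of $U$ generate $F$ and give an exact sequence
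\[
 0\to F'F^{-1}\to F'\oplus F'\to F'F\to0 .
\]
Since $\deg F'F^{-1}\geq h-2(j+g+1)>2g-2$, we conclude that $U\cdot H^0(F')=H^0(F'F)=H^0(LM^d(-Z))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
We check the hypotheses of Proposition \ref{prop:variance}. Condition (A) holds because $\log_q\mu=(n+1-d)e-h+O(1)\geq h/10-O(1)$.

For (B), note that $x\notin\cG$ exactly when some nonzero $\beta\in H^0(AM)^*$ kills every $x_aH^0(A)$. For a given $\beta$ this has probability $q^{-(n+1)\rk\beta}$, where $\rk\beta$ is the rank of the pairing that $\beta$ defines on $H^0(A)\times H^0(M)$. The $\beta$ of rank $h^0(A)$ contribute $O(q^{e-nj})=o(1)$ in total.

Any other $\beta$ kills $sH^0(M)$ for some nonzero $s\in H^0(A)$. Let $Z\leq\operatorname{div}s$ be a minimal effective divisor such that $\beta$ kills $H^0(AM(-Z))$, and let $k=\deg Z\leq j$. Both $H^0(M)$ and $H^0(AM)$ restrict surjectively to $Z$. By minimality, $\beta$ induces a perfect pairing between $A|_Z$ and $M|_Z$. Thus
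\[
 \rk\beta=h^0(A)-h^0(A(-Z))\geq k-g .
\]
If $k\leq r$ and $x$ has no common zero on $W_r$, then $\sum_ax_aH^0(A)$ restricts surjectively to $Z$, so $\beta$ cannot kill it. Each $Z$ accounts for at most $q^k$ functionals. Therefore $b_r\ll\sum_{k>r}q^{2k-(n+1)k}+o(1)$, which proves (B).

For (C), fix $x\in\cG$ and an effective divisor $Z$ of degree $k$. The $y\in\cX$ whose minors with $x$ vanish on $Z$ form a linear subspace. If $k\leq e-2g+1$, then $H^0(M)$ restricts surjectively to $Z$, and the subspace has codimension $nk$. For larger $k$ the codimension is at least $n(e-2g+1)$, as we see by passing to a subdivisor over $\overline\F_q$. By Lemma \ref{lem:curvelinked}, a tuple $y$ with divisor $Z$ occurs with at most $q^k$ functionals $\beta$, all of which are $r$-major if $k\leq r$. Hence
\[
 c_r\ll\sum_{k>r}q^{(2-n)k}+q^{2(e+j)-ne}.
\]
Since $n\geq3$ and $2j-e\to-\infty$, this proves (C).
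\end{proof}

\section{Rank probabilities}\label{sec:rank}

From now on $Y\subset\P^\nu$ is arbitrary. Its homogeneous coordinate ring $R$ is a domain and a quotient of $\F_q[t_0,\dots,t_\nu]$, and $R_a=H^0(\cO(a))$ for large $a$. The letters $C$ and $c$ denote positive constants which depend only on $Y\subset\P^\nu$ and may change from line to line.

Fix a monomial order. A monomial is \emph{standard} for a homogeneous ideal $\fa\subset R$ if it is not the leading monomial of a polynomial with image in $\fa$. The standard monomials form a basis of $R/\fa$, and their divisors are standard. We write $w_l$ for the exponent of $t_l$ in a monomial $w$. Passing to the initial ideal preserves the Krull dimension $m+1$ of $R$. So there is a constant $c_0$ such that
\begin{equation}\label{eq:c0}
 \text{a standard monomial has at most $m+1$ exponents that are $\geq c_0$.}
\end{equation}

\begin{lemma}\label{lem:growth}
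If $F$ is a graded quotient of $R^{\oplus s}$, then $\dim F_D\leq C(D/a)^m\dim F_a$ for $1\leq a\leq D$.
\end{lemma}

\begin{proof}
Filtering $F$ by the images of the summands, we reduce to $F=R/\fa$. To each standard monomial $w$ of degree $D$ assign a monomial $u$ of degree $a$ with $|u_l-aw_l/D|<1$ for all $l$. Then $u$ divides $w$, so it is standard. By \eqref{eq:c0}, we can specify $w$ by choosing $m+1$ indices, exponents less than $c_0$ at the other indices, and the exponents at $m$ of the chosen indices. Given $u$, each of the latter lies in an interval of length $2D/a$. So each $u$ occurs at most $C(D/a)^m$ times.
\end{proof}

\begin{definition}
For $\beta\in R_D^*$, let $\fa_\beta$ be the ideal whose degree $a$ part is $\{G\in R_a:\beta(GR_{D-a})=0\}$, and put $\rk_a\beta=\dim(R/\fa_\beta)_a$.
\end{definition}

Thus $\rk_a\beta$ is the rank of the Hankel, or catalecticant, pairing on $R_a\times R_{D-a}$; see \cite{IK}. For $0\leq a\leq D$ we have $\rk_a\beta=\rk_{D-a}\beta$, and this is positive if $\beta\neq0$. Applying Lemma \ref{lem:growth} in degrees $D-a\leq D-a'$ gives
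\begin{equation}\label{eq:monotone}
 \rk_{a'}\beta\leq C\rk_a\beta\qquad(0\leq a'\leq a\leq D/2).
\end{equation}

\begin{lemma}\label{lem:lowrank}
For each $z\geq1$ there are $r$ and $a_0$ such that, if $a_0\leq a\leq D/2$, every $\beta\in R_D^*$ with $\rk_a\beta\leq z$ is $r$-major.
\end{lemma}

\begin{proof}
By \eqref{eq:monotone} there is an integer $i$, depending only on $z$ and $Y$, with $\rk_i\beta\leq i$ as soon as $a\geq i$. Let $\fb$ be the ideal generated by $(\fa_\beta)_i$. Macaulay's theorem \cite[Theorem 4.2.10]{BH} implies that if the Hilbert function of a standard graded algebra is at most $i$ in degree $i$, then it is nonincreasing from that degree on. So $\fb$ defines a finite subscheme of $Y$. Since $R_i$ is finite, only finitely many ideals $\fb$ arise. Choose $r$ so that $W_r$ contains all these subschemes, and $a_0\geq i$ so that each $\fb$ agrees with its saturation in degrees at least $2a_0$. Then an element of $R_D$ that vanishes on $W_r$ lies in $\fb_D$, and $\beta$ kills it.
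\end{proof}

\begin{proposition}\label{prop:count}
Let $D$ be large in terms of $Y\subset\P^\nu$, and let $z\geq1$.
\begin{enumerate}
\item[(a)] If $1\leq a\leq D/2$, then at most $q^{C(D/a)^mz}$ functionals $\beta\in R_D^*$ have $\rk_a\beta\leq z$.
\item[(b)] If $1\leq a\leq D/(3\nu+3)$, then at most $q^{C(D/a)^{m-1/m}z}$ of them also have $(\fa_\beta)_{2a}\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $a_1=\lfloor D/(3\nu+3)\rfloor$. By \eqref{eq:monotone} we may assume $a\leq a_1$ in both parts. Call $\lfloor D/2\rfloor$ and $\lceil D/2\rceil$ the \emph{middle degrees}. For $0\leq i\leq\nu$, consider the monomials $w$ of middle degree that are standard for $\fa_\beta$ and whose largest exponent is $w_i$. Let $\Omega_i$ be the set of vectors $v=(v_l)_{l\neq i}$ of nonnegative integers such that $v\leq(w_l)_{l\neq i}$ for one of these $w$. It is closed under decreasing coordinates. Since $w_i\geq a_1\geq c_0$, we have two further properties:
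\begin{enumerate}
\item[(i)] each $v\in\Omega_i$ has at most $m$ coordinates that are $\geq c_0$;
\item[(ii)] for $a'\leq a_1$, at most $\rk_{a'}\beta$ elements of $\Omega_i$ have coordinate sum at most $a'$.
\end{enumerate}
Indeed, (i) follows from \eqref{eq:c0}. In (ii), multiplying $t^v$ by a suitable power of $t_i$ gives a divisor of $w$ of degree $a'$.

\emph{Step 1: for $z'\geq1$, at most $q^{Cz'}$ functionals have $\#\Omega_i\leq z'$ for all $i$.}
We can encode $\Omega_i$ by exploring it from the origin and recording which of the $\nu$ successors of each element belong to it. So there are at most $2^{\nu z'+1}$ choices for each $\Omega_i$. It follows that there are at most $2^{Cz'}$ choices for the set of standard monomials of middle degree. Fix this set.

Factor each monomial of degree $D$ as $w=uu'$, where $u$ and $u'$ have middle degree and $|u_l-u_l'|\leq1$ for all $l$. Call $w$ \emph{free} if $u$ or $u'$ is standard. There are at most $Cz'$ free monomials, and we claim that $\beta$ is determined by its values on them. The argument is the one underlying the Berlekamp--Massey--Sakata algorithm \cite{Sakata}. Suppose that $\beta$ and $\beta'$ agree on all monomials smaller than $w=uu'$, and that $w$ is not free. Choose monic homogeneous polynomials $G$ and $G'$, with leading monomials $u$ and $u'$, whose images lie in $\fa_\beta$ and $\fa_{\beta'}$ respectively. Then $\beta(GG')=0=\beta'(GG')$, so $\beta(w)=\beta'(w)$. The claim follows by induction.

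\emph{Step 2: proof of (a).}
Let $\lambda=\lceil\nu D/a\rceil$. The map $v\mapsto(\lfloor v_l/\lambda\rfloor)_l$ sends $\Omega_i$ to elements of $\Omega_i$ with coordinate sum at most $a$. By (i) its fibres have size at most $C\lambda^m$. So (ii) gives $\#\Omega_i\leq C(D/a)^mz$, and Step 1 applies.

\emph{Step 3: proof of (b).}
The ring $R$ is a domain with Hilbert polynomial of degree $m$. So a nonzero element of $(\fa_\beta)_{2a}$ gives
\[
 \rk_{a_1}\beta\leq\dim R_{a_1}-\dim R_{a_1-2a}\leq CaD^{m-1}.
\]
If $v\in\Omega_i$, every nonnegative integer vector bounded by $v/(3\nu+3)$ has coordinate sum at most $a_1$. By (ii), $\prod_l(v_l+1)\leq\theta^m$, where $\theta=Ca^{1/m}D^{1-1/m}$. Hence at most $m-1$ coordinates of $v$ are $\geq\theta$. Repeat Step 2, dividing these coordinates by $\lambda$ and the others by $\lambda'=\min(\lambda,\lceil\nu\theta/a\rceil)$. The image still has coordinate sum at most $a$, and the fibres now have size at most $C\lambda^{m-1}\lambda'\leq C(D/a)^{m-1/m}$. We conclude by (ii) and Step 1.
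\end{proof}

For an $s\times s'$ matrix $G$ with entries in $R_a$, write
\[
 \delta_b(G)=\dim\operatorname{coker}\big(G\colon R_b^{\oplus s'}\to R_{a+b}^{\oplus s}\big).
\]

\begin{corollary}\label{cor:matrix}
For each $s$ there is $s'$, depending only on $s$ and $Y\subset\P^\nu$, with the following property. If $a$ and $b$ are large, $b\leq a\leq2mb$, and $G$ is a uniformly random $s\times s'$ matrix over $R_a$, then $\E\,q^{\delta_b(G)}\leq2$.
\end{corollary}

\begin{proof}
The number $q^{\delta_b(G)}$ counts the tuples $(\beta_1,\dots,\beta_s)$ in $R_{a+b}^*$ that kill the image of $G$. A tuple with $\max_i\rk_b\beta_i=z$ does so with probability at most $q^{-s'z}$, because the columns are independent. By Proposition \ref{prop:count}(a) there are at most $q^{Csz}$ such tuples. For $s'\geq Cs+1$ the mean is at most $\sum_{z\geq0}q^{-z}\leq2$.
\end{proof}

\section{Generation probabilities}\label{sec:generation}

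When $n$ is close to $d^m$, condition (A) forces the degree $e$ of a solution to be much larger than the degree of the coefficients of $f$. We nevertheless need $f\mapsto f(x)$ to be surjective. For $x\in R_e^{n+1}$, write $I_x\subset R$ for the ideal generated by its coordinates.

\begin{proposition}\label{prop:generation}
Let $1\leq k\leq m$ and $C_1\geq1$, and let $n$ be large in terms of $Y\subset\P^\nu$ and $C_1$. Suppose that $e,j\to\infty$, with $e$ even, $j\leq e/2$ and $(e/j)^m\leq C_1n^{k-1}$. Then for $x$ uniformly random in $R_e^{n+1}$,
\[
 \lim_{r\to\infty}\limsup_{e,j}\Prob\big(x\text{ has no common zero on }W_r\text{, and }(I_x^k)_{ke+j}\neq R_{ke+j}\big)=0 .
\]
\end{proposition}

\begin{proof}
Constants may now also depend on $C_1$. Choose $k$ disjoint blocks of $n_1=\lfloor(n+1)/k\rfloor$ coordinates of $x$. Put $U_0=R_j$ and $U_i=\sum_lx_lU_{i-1}$, where $l$ runs over the $i$-th block. Then $U_i\subset(I_x^i)_{ie+j}$. The idea is that a random matrix over $U_i$ rarely has a large cokernel, and that the rate of decay improves by a factor of order $n$ at each step.

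Define matrix sizes by descending induction. Let $s_{k-1}=1$, let $s_i'$ be given by Corollary \ref{cor:matrix} for $s=s_i$, and let $s_{i-1}=s_is_i'$. These do not depend on $n$. Fix $\eta>0$.

\emph{Claim.} For $0\leq i\leq k-1$ there are $\kappa_i\in[cn^{i+1-k},1]$ and $B_i=B_i(n,\eta)$ such that, with probability at least $1-i\eta$ over the first $i$ blocks,
\begin{equation}\label{eq:spread}
 \E_G\,q^{\kappa_i\delta_{e/2}(G)}\leq B_i,
\end{equation}
where $G$ is a uniformly random $s_i\times s_i'$ matrix over $U_i$.

For $i=0$, Lemma \ref{lem:growth} gives $\delta_{e/2}(G)\leq C(e/j)^m\delta_j(G)\leq Cn^{k-1}\delta_j(G)$. So the claim follows from Corollary \ref{cor:matrix} with $a=b=j$.

Let $i\geq1$, and fix a space $U_{i-1}$ satisfying \eqref{eq:spread}. We can generate $G$ as $\sum_lx_lG_l$, with the $G_l$ independent and uniformly random over $U_{i-1}$. Write the $G_l$ as the columns of an $s_{i-1}\times n_1$ matrix $H$. If $H$ is fixed and the $i$-th block of $x$ varies, then $G$ is uniformly distributed on a subspace of codimension $\delta_e(H)$ in the space of all $s_i\times s_i'$ matrices over $R_{ie+j}$. Corollary \ref{cor:matrix} therefore gives
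\[
 \E_x\,q^{\delta_{e/2}(G)}\leq2q^{\delta_e(H)}.
\]
The matrix $H$ contains $w=\lfloor n_1/s_{i-1}'\rfloor\geq cn$ independent submatrices $H_1,\dots,H_w$ of size $s_{i-1}\times s_{i-1}'$. For each of them, Lemma \ref{lem:growth} gives $\delta_e(H)\leq\delta_e(H_v)\leq C\delta_{e/2}(H_v)$. Hence $\delta_e(H)\leq(C/w)\sum_v\delta_{e/2}(H_v)$. Put $\kappa_i=\min(1,w\kappa_{i-1}/C)$. By Jensen's inequality and independence,
\[
 \E_x\E_H\,q^{\kappa_i\delta_{e/2}(G)}\leq2\,\E_H\,q^{\kappa_i\delta_e(H)}\leq2B_{i-1}^w .
\]
Markov's inequality now proves the claim, with $B_i=2B_{i-1}^w/\eta$.

Fix $U=U_{k-1}$ satisfying \eqref{eq:spread}, and write $\kappa=\kappa_{k-1}\geq c$, $B=B_{k-1}$ and $s'=s_{k-1}'$. For $\beta\in R_{ke+j}^*$, let $\omega(\beta)$ be the rank of the pairing that $\beta$ defines on $U\times R_e$. With probability $q^{-s'\omega(\beta)}$, all entries of a random $1\times s'$ matrix $G$ over $U$ lie in $\fa_\beta$. In that case its cokernel surjects onto the degree $ke+j-e/2$ part of $R/\fa_\beta$, so $\delta_{e/2}(G)\geq\rk_{e/2}\beta$. Thus \eqref{eq:spread} implies
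\[
 s'\omega(\beta)\geq\kappa\rk_{e/2}\beta-\log_qB .
\]
As the last block varies, $\beta$ kills $U_k$ with probability $q^{-n_1\omega(\beta)}$. By Proposition \ref{prop:count}(a), the probability that some $\beta$ with $\rk_{e/2}\beta>z_0$ kills $U_k$ is at most
\[
 B^{n_1/s'}\sum_{z>z_0}q^{(C-\kappa n_1/s')z}.
\]
We take $n$ so large that $\kappa n_1/s'\geq C+1$, a requirement that does not involve $\eta$. Then the displayed quantity is less than $\eta$ for a suitable $z_0=z_0(n,\eta)$.

By Lemma \ref{lem:lowrank}, the remaining $\beta$ are $r$-major once $r$ is large in terms of $z_0$. If $x$ has no common zero on $W_r$, then $(I_x^k)_{ke+j}$ restricts surjectively to $W_r$ for large $j$, so no nonzero $r$-major functional kills it. The upper limit in the statement is therefore at most $k\eta$ for all large $r$.
\end{proof}

\section{Obtaining sections in higher dimension}\label{sec:final}

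Let $L=\cO(h)$ with $h$ large, and let $n\geq\max(d^m,n_0)$. Put $d_0=3\nu+3$, so that $d_0\geq3m+3$. We choose parameters as follows:
\[
\begin{array}{llll}
 k=m, & e=2^md^{m-1}h, & j=\lfloor h/3\rfloor & \text{if }d\geq d_0,\\[2pt]
 k=1, & e=2j, & j=\lfloor h/(2d_0)\rfloor & \text{if }d<d_0 .
\end{array}
\]
Set $M=\cO(e)$ and $D=de+h$, so that $\cX=R_e^{n+1}$ and $T=R_D$. In both cases the hypotheses of Proposition \ref{prop:generation} on $e$ and $j$ hold, with $C_1$ depending only on $m$. We also have
\begin{equation}\label{eq:params}
 2k\leq d,\qquad 2j+1\leq h,\qquad D\geq d_0e,\qquad \lim_{h\to\infty}(D/e)^m<n+1 .
\end{equation}
The last inequality follows from $(d+2^{-m}d^{1-m})^m<d^m+1$ in the first case, and by taking $n_0\geq(2d_0)^m$ in the second.

Let $\cG$ be the set of $x\in\cX$ with $(I_x^k)_{ke+j}=R_{ke+j}$. Such $x$ have no common zero. For $x\in\cG$, the ideals $I_x^i$ with $i\leq k$ contain $R_a$ for all $a\geq ke+j$. Induction on $i$ then gives
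\begin{equation}\label{eq:powers}
 (I_x^i)_a=R_a\qquad\text{whenever }a\geq\max(i,k)\,e+j .
\end{equation}
In particular, $f\mapsto f(x)$ is surjective.

\begin{lemma}\label{lem:minors}
If $x,y\in\cG$ and $\beta$ satisfy \eqref{eq:linked}, then every minor $x_ay_b-x_by_a$ lies in $\fa_\beta$.
\end{lemma}

\begin{proof}
Let $E$ be the kernel of the surjection $\Sym^k\cO^{n+1}\to\cO(ke)$ that evaluates degree $k$ forms at $x$. Serre vanishing and the definition of $\cG$ give $H^1(E(j))=0$. Serre vanishing alone gives $H^i(E(j+1-i))=0$ for $i\geq2$. So $E$ is $(j+1)$-regular, and the Castelnuovo--Mumford theorem \cite[Lecture 14]{Mumford} yields
\begin{equation}\label{eq:regular}
 H^0(E(e))=R_{e-j-1}\cdot H^0(E(j+1)).
\end{equation}

Let $Q\in H^0(E(j+1))$. Apply \eqref{eq:linked} to $f=QG$, where $G$ has degree $d-k$ and coefficients in $R_{h-j-1}$. By \eqref{eq:params} and \eqref{eq:powers}, the values $G(y)$ fill $R_{D-ke-j-1}$. Hence $Q(y)\in\fa_\beta$. By \eqref{eq:regular}, the same holds for every $Q\in H^0(E(e))$.

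Take $Q$ to be $x_aX_b-x_bX_a$ times a monomial of degree $k-1$ in the $X_i$. We find that $\beta$ kills $(x_ay_b-x_by_a)(I_y^{k-1})_{D-2e}$. Since $D-2e\geq ke+j$, we have $(I_y^{k-1})_{D-2e}=R_{D-2e}$ by \eqref{eq:powers}.
\end{proof}

\begin{lemma}\label{lem:codim}
Let $x\in\cG$ and $\beta\in R_D^*$. The $y\in\cX$ whose minors with $x$ all lie in $\fa_\beta$ form a subspace of codimension at least $\frac{n}{m+1}\rk_e\beta$.
\end{lemma}

\begin{proof}
We may extend scalars to $\overline\F_q$ and make the same linear change of coordinates in $x$ and $y$. We may therefore assume that $x_0,\dots,x_m$ have no common zero on $Y$. Their Koszul complex is then an exact complex of sheaves. As $D-e\geq(m+2)e$, Serre vanishing shows that the ideal they generate contains $R_{D-e}$.

Write $\bar R=R/\fa_\beta$. If $G\in R_e$ satisfies $x_iG\in\fa_\beta$ for $0\leq i\leq m$, it follows that $\beta(GR_{D-e})=0$. In other words, the map $(x_0,\dots,x_m)\colon\bar R_e\to\bar R_{2e}^{\,m+1}$ is injective. One of its components, say multiplication by $x_0$, has rank at least $\rk_e\beta/(m+1)$. On the subspace $y_0=0$, our conditions include $x_0y_b\in\fa_\beta$ for $b=1,\dots,n$. These already have the stated codimension.
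\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:singular}]
We check the hypotheses of Proposition \ref{prop:variance}. We have $\log_q\mu=(n+1)\dim R_e-\dim R_D$, and the Hilbert polynomial of $R$ has degree $m$. So (A) follows from \eqref{eq:params}. Condition (B) is Proposition \ref{prop:generation}.

For (C), fix $z_0\geq1$. By Lemma \ref{lem:lowrank}, for large $r$ and $h$ every $r$-minor $\beta$ has $\rk_e\beta>z_0$. If $(y,\beta)\in\mathcal C_r(x)$, then Lemma \ref{lem:minors} places the minors of $x$ and $y$ in $\fa_\beta$. They are not all zero, so $(\fa_\beta)_{2e}\neq0$. We count such $\beta$ by Proposition \ref{prop:count}(b) with $a=e$, noting that $(D/e)^{m-1/m}\leq(n+1)^{1-1/m^2}$. We count $y$ by Lemma \ref{lem:codim}. This gives
\[
 c_r\leq\sum_{z>z_0}q^{\left(C(n+1)^{1-1/m^2}-n/(m+1)\right)z}\leq\sum_{z>z_0}q^{-z},
\]
provided that $n_0$ is large in terms of $Y\subset\P^\nu$. Since $z_0$ was arbitrary, (C) holds.

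We have thus established \eqref{eq:goal}. Theorem \ref{thm:singular} follows from Lemma \ref{lem:tail} and \eqref{eq:zeta}, which also show that $\prod_P\rho_P^+>0$. When $Y$ is smooth, Lemma \ref{lem:smooth} and \eqref{eq:upper} give Theorem \ref{thm:main}.
\end{proof}

\end{document}
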